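\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{assu}[subsubsection]{Assumption}
\theoremstyle{remark}
\newtheorem{nota}[subsubsection]{Notations}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Ker}{\operatorname{Ker}}

\title[Imperfect fields and Milnor K-theory]{Imperfect fields\\ and Milnor K-theory modulo $p$}
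\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Milnor K-theory modulo $p$ of an arbitrary field determines all its residue fields of characteristic $p$ and degree of imperfection at least two. In particular, every field of this kind is determined by its own Milnor K-theory modulo $p$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Setup}

Let $p$ be a prime and $K$ a field of any characteristic. Put $k_n(K)=K^M_n(K)/p$. Thus $k_1(K)=K^*/K^{*p}$, and $k_2(K)$ is generated by the bilinear symbols $\{a,b\}$, subject to $\{x,1-x\}=0$. A linear isomorphism $\theta: k_1(K)\to k_1(L)$ is called {\em compatible} if
$$
\{a,b\}=0 \iff \{\theta a,\theta b\}=0
$$
for all $a,b\in k_1(K)$. Any isomorphism of graded rings $k_*(K)\to k_*(L)$ has this property in degree one.

Let $\cO$ be a valuation ring of $K$, with maximal ideal $\m$ and residue field $\ka$. We allow $\cO=K$. Denote by $U_\cO$ and $U^1_\cO$ the images of $\cO^*$ and $1+\m$ in $k_1(K)$, so that
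$$
U_\cO/U^1_\cO=k_1(\ka).
$$
We call $\cO$ {\em admissible} if $\ka$ has characteristic $p$ and $[\ka:\ka^p]\ge p^2$.

\subsection*{Main theorem}

No finiteness condition is imposed on the fields or on the valuations below.

\begin{Theo}\label{thm:main}
Let $K$ and $L$ be fields and $\theta:k_1(K)\to k_1(L)$ a compatible isomorphism. For every admissible ring $\cO$ of $K$ there is a unique admissible ring $\cO'$ of $L$ with
$$
\theta(U_\cO)=U_{\cO'},\qquad \theta(U^1_\cO)=U^1_{\cO'}.
$$
Moreover,

$\bullet$ the map $\cO\mapsto\cO'$ is a bijection which respects inclusions;

$\bullet$ the induced map $k_1(\ka)\to k_1(\ka')$ equals $c\cdot\sigma_*$, for a unique isomorphism of residue fields $\sigma:\ka\to\ka'$ and a unique $c\in\F_p^*$.
\end{Theo}

The trivial valuation yields a solution of the reconstruction problem for Milnor K-theory modulo the characteristic.

\begin{Coro}\label{cor:charp}
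Let $K$ be a field of characteristic $p$ with $[K:K^p]\ge p^2$ and let $L$ be any field. Every compatible isomorphism $k_1(K)\to k_1(L)$ equals $c\cdot\sigma_*$, for a unique field isomorphism $\sigma:K\to L$ and a unique $c\in\F_p^*$.
\end{Coro}

This applies, for instance, to $\F_p((x))((y))$ and to the separable closure of $\F_p(x,y)$. The field itself is recovered, and not only its perfect closure. The bound $p^2$ is optimal. If $[K:K^p]=p$ then $k_2(K)$ embeds into $\Omega^2_K=0$, by the theorem of Bloch, Gabber and Kato \cite{BK}, and $k_1(K)$ is just a vector space of the same cardinality as $K$.

In characteristic zero we obtain a statement about Galois groups. For a profinite group $G$ consider the closed subgroups $G^{(2)}=G^p[G,G]$ and $G^{(3)}=(G^{(2)})^p[G^{(2)},G]$, and put $G^{[3]}=G/G^{(3)}$. Let $G_K$ be the absolute Galois group of $K$.

\begin{Coro}\label{cor:galois}
Let $K$ and $L$ be fields of characteristic zero containing the $p$-th roots of unity. An isomorphism $G_K^{[3]}\simeq G_L^{[3]}$ induces an inclusion preserving bijection between the admissible rings of $K$ and those of $L$, together with isomorphisms of the corresponding residue fields.
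\end{Coro}

For $p=2$, Corollary~\ref{cor:charp} is essentially the theorem of Baeza and Moresi on Witt equivalence in characteristic two \cite{BM}. For odd primes, the reconstruction theorems known to us concern function fields. We refer to \cite{BT2}, \cite{CP} for integral Milnor K-theory, and to \cite{OAI} for K-theory modulo a prime different from the characteristic, over an algebraically closed field of constants. Valuations of general fields are detected in small Galois groups in \cite{EM}, \cite{To}. These results describe inertia and decomposition subgroups, but they do not recover the addition in a residue field.

We recall two further preprints whose texts we could not consult. One is a companion to \cite{OAI} on function fields over algebraically closed fields, modulo the characteristic. The other is a note of Topaz on alternating pairs with general coefficients, for fields of positive characteristic. We claim no priority for the corresponding cases of Corollary~\ref{cor:charp} and Theorem~\ref{thm:alt}, and we use neither preprint.

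\subsection*{Structure of the proof}

We study homomorphisms $\Phi$ from $K^*$ to a vector space such that $\Phi(x)$ and $\Phi(1-x)$ are always proportional. As in \cite{BT1}, this condition is read as a statement about collinear points of an affine space. With coefficients in $\F_p$ or $\Z_p$ it forces the existence of inertia elements. We take coefficients in a large field $F$, namely in the residue field which we want to recover. Then a second kind of solution appears, the map $x\mapsto dx/x$. It remembers the field, because
$$
\frac{d(1-x)}{1-x}=\frac{x}{x-1}\cdot\frac{dx}{x}.
$$

In Sections~\ref{sect:alt} and \ref{sect:val} we prove that there are no other solutions. The factor of proportionality between $\Phi(1-x)$ and $\Phi(x)$ defines a partial function $\la$ from $K$ to $\PP^1(F)$. Either $\la$ extends to a place, or its values outside one direction are $0$ and $\infty$. In the second case we use the method of rigid elements \cite{Wa}, \cite{AEJ}.

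Section~\ref{sect:log} treats the solutions whose values are logarithmic forms. In Section~\ref{sect:res} we pull back the logarithmic differential of an admissible ring of $L$ along $\theta$, and show that the result is a solution of the second kind. Galois groups appear in Section~\ref{sect:galois}.

\section{Alternating maps}\label{sect:alt}

\subsection{Notations}

Let $K$ and $F$ be arbitrary fields and $V$ a vector space over $F$. The {\em rank} of a subset of $V$ is the dimension of its span, and the rank of a map to $V$ is the rank of its image. For a valuation ring $\cO$ we write $\bar x\in\ka$ for the residue of $x\in\cO$.

We compute in $\PP^1(F)=F\cup\{\infty\}$ by the usual rules. In particular, $1-\infty=\infty$, and every product except $0\cdot\infty$ is defined.

Let $\iota:\ka\to F$ be an embedding of fields. A {\em derivation over $\iota$} is an additive map $\partial:\ka\to V$ with $\partial(xy)=\iota(x)\partial y+\iota(y)\partial x$.

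\subsection{Definitions}

\begin{defn}
A homomorphism $\Phi:K^*\to V$ is {\em alternating} if $\Phi(x)\wedge\Phi(1-x)=0$ for all $x\neq 0,1$.
\end{defn}

\begin{defn}
Let $\Phi:K^*\to V$ be a homomorphism and $\cO$ a valuation ring of $K$ with $\Phi(1+\m)=0$. We say that $\Phi$ is

$\bullet$ {\em tame at $\cO$} if $\Phi(\cO^*)$ has rank $\le 1$;

$\bullet$ {\em differential at $\cO$} if $\Phi(\cO^*)$ has rank $\ge2$ and there are an embedding $\iota:\ka\to F$ and a derivation $\partial:\ka\to V$ over $\iota$ such that
$$
\Phi(x)=\partial\bar x/\iota(\bar x)\quad\text{for all } x\in\cO^*.
$$
\end{defn}

In the second case, if $x\in\cO^*$ and $\Phi(x)\neq0$, then $\bar x$ is not in the prime field, $1-x$ is a unit, and
\begin{equation}\label{eqn:ratio}
\Phi(1-x)=\frac{\iota(\bar x)}{\iota(\bar x)-1}\,\Phi(x).
\end{equation}

\begin{lemm}\label{lemm:converse}
If $\Phi(-1)=0$ and $\Phi$ is tame or differential at $\cO$, then $\Phi$ is alternating.
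\end{lemm}

\begin{proof}
For $x\in\m$ we have $\Phi(1-x)=0$, and symmetrically for $1-x\in\m$. For $x\notin\cO$ we have $1-x=-x(1-1/x)$, so that $\Phi(1-x)=\Phi(x)$. In the remaining case $x$ and $1-x$ are units, and we use the definition or \eqref{eqn:ratio}.
\end{proof}

\begin{thm}\label{thm:alt}
An alternating map $\Phi:K^*\to V$ of rank $\ge2$ is tame or differential at some valuation ring $\cO$ of $K$. If it is differential at $\cO$, then $\cO$ and $\iota$ are uniquely determined by $\Phi$.
\end{thm}

The proof is completed in Section~\ref{sect:conclusion}.

\subsection{First properties}

\begin{assu}
Until the end of Section~\ref{sect:val}, $\Phi$ is an alternating map of rank $\ge2$.
\end{assu}

\begin{lemm}\label{lemm:collinear}
One has $\Phi(-1)=0$. If $a,b$ and $a+b$ are nonzero, then $\Phi(a),\Phi(b),\Phi(a+b)$ lie on an affine line.
\end{lemm}

\begin{proof}
The identity
\begin{equation}\label{eqn:minus}
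-x=(1-x)/(1-1/x)
\end{equation}
shows that $\Phi(x)\wedge\Phi(-x)=0$. Thus $\Phi(x)\wedge\Phi(-1)=0$ for all $x$, and $\Phi(-1)=0$ since the rank is $\ge2$. For the second claim, apply the definition to $x=a/(a+b)$.
\end{proof}

\begin{nota}
For $\Phi(x)\neq0$ define $\mu(x)\in F$ and $\la(x)\in\PP^1(F)\setminus\{1\}$ by
$$
\Phi(1-x)=\mu(x)\Phi(x),\qquad \la(x)=\frac{\mu(x)}{\mu(x)-1}.
$$
We call $x$ {\em small} if $\Phi(x)\neq0$ and $\Phi(1-x)=0$; then $\la(x)=0$. Put
$$
N=\{x\in K^*\mid \Phi(x)\neq0,\ \la(x)\in F^*\},
$$
and let $W\subset V$ be the span of $\Phi(N)$.
\end{nota}

If $\Phi(x)\neq0$ then $\mu(1/x)=1-\mu(x)$, by \eqref{eqn:minus}. Hence
\begin{equation}\label{eqn:inverse}
\la(1/x)=1/\la(x).
\end{equation}
If also $\Phi(1-x)\neq0$ then $\mu(1-x)=1/\mu(x)$. Hence
\begin{equation}\label{eqn:one-minus}
\la(1-x)=1-\la(x).
\end{equation}
In particular, $N$ is stable under $x\mapsto1/x$ and $x\mapsto1-x$, and the inverse of a small element is never small.

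\subsection{Independent elements}

The next lemma is a form of the theorem of Menelaus.

\begin{lemm}\label{lemm:menelaus}
Assume that $\Phi(x),\Phi(y)$ are linearly independent and that $\la(x)\la(y)$ is defined. Then $\la(xy)=\la(x)\la(y)$.
\end{lemm}

\begin{proof}
Put $\alpha=\mu(x)$, $\beta=\mu(y)$, $\gamma=\mu(xy)$. In the basis $\Phi(x),\Phi(y)$, the three terms of
\begin{equation}\label{eqn:xy}
(1-x)+x(1-y)=1-xy
\end{equation}
are mapped to $(\alpha,0)$, $(1,\beta)$ and $(\gamma,\gamma)$. These points are collinear, so that
$$
\gamma(\alpha+\beta-1)=\alpha\beta.
$$
If $\alpha+\beta=1$ then $\{\alpha,\beta\}=\{0,1\}$, and $\la(x)\la(y)$ is undefined. Therefore
$$
\gamma=\frac{\alpha\beta}{\alpha+\beta-1},\qquad
\gamma-1=\frac{(\alpha-1)(\beta-1)}{\alpha+\beta-1},
$$
and the claim follows.
\end{proof}

\begin{lemm}\label{lemm:principal}
Let $t$ be small, $u=1-t$ and $\Phi(z)\notin F\Phi(t)$. Then
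$$
\la(z/u)=\la(z)=\la(zu).
$$
\end{lemm}

\begin{proof}
Since $\Phi(u)=0$, the point $\Phi(u-z)$ lies on the line $F\Phi(z)$. Since $u-z=(1-z)-t$, it also lies on the line joining $\Phi(1-z)\in F\Phi(z)$ to $\Phi(t)\notin F\Phi(z)$. Thus $\Phi(u-z)=\Phi(1-z)$, and $\mu(z/u)=\mu(z)$. Replacing $z$ by $zu$ gives the other equality.
\end{proof}

\section{Valuations}\label{sect:val}

\subsection{The differential case}\label{sect:diff}

Places are known to arise from maps of planes which preserve collinearity \cite{CV}. Here the place is the function $\la$ itself.

\begin{prop}\label{prop:diff}
If $\dim W\ge2$ then $\Phi$ is differential at some valuation ring.
\end{prop}

We first extend $\la$ to all of $K^*$. For $\Phi(x)=0$ and $n\in N$ put
\begin{equation}\label{eqn:extend}
\la(x)=\la(xn)/\la(n).
\end{equation}
This does not depend on $n$. Indeed, if $n,n'\in N$ have independent images then, by Lemma~\ref{lemm:menelaus},
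$$
\la(xn)\la(n')=\la(xnn')=\la(xn')\la(n).
$$
Two elements of $N$ with proportional images are compared through a third one. Note that $\la(1)=1$.

\begin{lemm}\label{lemm:mult}
For all $x,y\in K^*$ one has $\la(1/x)=1/\la(x)$, and $\la(xy)=\la(x)\la(y)$ whenever the right side is defined.
\end{lemm}

\begin{proof}
We claim that
\begin{equation}\label{eqn:xn}
\la(xn)=\la(x)\la(n)\quad\text{for all } x\in K^*,\ n\in N.
\end{equation}
This is known if $\Phi(x)$ is zero or independent of $\Phi(n)$. Otherwise choose $n'\in N$ with $\Phi(n')\notin F\Phi(n)$. The known cases give
$$
\la(xn)\la(n')=\la(xnn')=\la(xn')\la(n)=\la(x)\la(n')\la(n),
$$
which proves the claim.

If $\Phi(x)=0$ then, by \eqref{eqn:xn} and \eqref{eqn:inverse},
$$
\la(1/x)\la(n)=\la(n/x)=1/\la(x/n)=\la(n)/\la(x).
$$
Thus \eqref{eqn:inverse} holds for all $x$.

Let $n_1,n_2\in N$ have independent images. Choose $e\in\{1,n_1\}$ with $\Phi(xe)\neq0$. The points $\Phi(y),\Phi(yn_1),\Phi(yn_2)$ are not collinear, so that $\Phi(ye')\notin F\Phi(xe)$ for some $e'\in\{1,n_1,n_2\}$. Apply Lemma~\ref{lemm:menelaus} to $xe$ and $ye'$, and cancel $\la(e)\la(e')$ using \eqref{eqn:xn}.
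\end{proof}

\begin{lemm}\label{lemm:add}
One has $\la(-1)=-1$, and $\la(1-x)=1-\la(x)$ for all $x\neq0,1$.
\end{lemm}

\begin{proof}
Take $n\in N$ and put $\nu=\la(n)\in F\setminus\{0,1\}$. By \eqref{eqn:minus} and \eqref{eqn:one-minus},
$$
\la(-1)\,\nu=(1-\nu)/(1-1/\nu)=-\nu.
$$

Put $y=1-x$. If $\Phi(x)$ and $\Phi(y)$ are both nonzero, use \eqref{eqn:one-minus}. If exactly one of them vanishes, we may assume that $x$ is small. Lemma~\ref{lemm:principal}, with $t=x$ and with $z\in N$ such that $\Phi(z)\notin F\Phi(x)$, gives $\la(y)=1$. This proves the formula for all arguments outside $\Ker\Phi$.

Now let $\Phi(x)=\Phi(y)=0$. Put $w=ny/(n-1)$, so that
$$
\frac{1-xn}{1-n}=1-w.
$$
Both $\Phi(xn)=\Phi(n)$ and $\Phi(w)=(1-\mu(n))\Phi(n)$ are nonzero. Applying $\la$ we get
$$
\frac{1-\nu\la(x)}{1-\nu}=1-\frac{\nu\la(y)}{\nu-1}
$$
in $\PP^1(F)$, that is, $\la(x)=1-\la(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
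Put $\la(0)=0$ and $\cO=\{x\in K\mid\la(x)\neq\infty\}$. By Lemma~\ref{lemm:mult}, $\cO$ is closed under products and contains $x$ or $1/x$, for each $x\in K^*$. By Lemma~\ref{lemm:add}, $-1\in\cO$ and $\la(1+w)=1+\la(w)$ for $w\in\cO$. Any two elements of $\cO$ can be written, in some order, as $x$ and $xw$ with $w\in\cO$. Then
$$
\la(x+xw)=\la(x)(1+\la(w))=\la(x)+\la(xw).
$$
Thus $\cO$ is a valuation ring and $\la:\cO\to F$ is a ring homomorphism with kernel $\m$. Let $\iota:\ka\to F$ be the induced embedding.

For $x\in\cO\setminus\{0,1\}$ we have
\begin{equation}\label{eqn:bary}
\la(x)\Phi(x)+\la(1-x)\Phi(1-x)=0.
\end{equation}
If $\Phi(x)\neq0$ this follows from the definition of $\la$ and Lemma~\ref{lemm:add}. The case $\Phi(1-x)\neq0$ is symmetric, and the remaining case is trivial. Taking $x\in\m$ we see that $\Phi(1+\m)=0$.

Define $\partial:\cO\to V$ by $\partial x=\la(x)\Phi(x)$ and $\partial0=0$. Clearly, $\partial(xy)=\la(x)\partial y+\la(y)\partial x$. We also have $\partial(1+w)=\partial w$ for $w\in\cO$: use \eqref{eqn:bary} with $x=-w$ if $w\neq0,-1$, and $\Phi(\pm1)=0$ otherwise. Hence
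$$
\partial(x+xw)=(1+\la(w))\partial x+\la(x)\partial w=\partial x+\partial(xw).
$$
So $\partial$ is additive. It vanishes on $\m$ and defines a derivation of $\ka$ over $\iota$. Finally, $N\subset\cO^*$, so that $\Phi(\cO^*)$ has rank $\ge2$.
\end{proof}

\subsection{The rigid case}

The construction in this section is that of \cite{Wa}, \cite{AEJ}. We give the details, since the general theory controls the units only up to a subgroup of index two, and this is not enough when $F$ has characteristic two.

\begin{prop}\label{prop:tame}
If $\dim W\le1$ then $\Phi$ is tame at some valuation ring.
\end{prop}

If $\Phi(x)\notin W$ then $\mu(x)\in\{0,1\}$, and exactly one of $x,1/x$ is small. Applying this to $x=-b/a$ we find that
\begin{equation}\label{eqn:rigid}
\Phi(a)-\Phi(b)\notin W\ \Longrightarrow\ \Phi(a+b)\in\{\Phi(a),\Phi(b)\}.
\end{equation}
Let $x,y$ be small, with $\Phi(x),\Phi(y)\notin W$. Then $xy\neq1$. We call the pair $x,y$ {\em exceptional} if $\Phi(1-xy)\neq0$.

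\begin{lemm}\label{lemm:exceptional}
There is a subspace $W_0\subset V$ of dimension $\le1$ which contains $W$ and the images of all exceptional pairs.
\end{lemm}

\begin{proof}
Let $x,y$ be exceptional and $t=1-xy$. By \eqref{eqn:xy} and \eqref{eqn:rigid}, $\Phi(t)=\Phi(x)$. By symmetry, $\Phi(t)=\Phi(y)$. If $\Phi(xy)=2\Phi(x)$ were nonzero, it would lie outside $W$, and we would have $\Phi(t)\in\{0,2\Phi(x)\}$, which is impossible. Thus $\Phi(xy)=0$ and $t$ is small. Put $\ell=F\Phi(x)$. By Lemma~\ref{lemm:principal},
\begin{equation}\label{eqn:exc}
\la(z/xy)=\la(z)=\la(zxy)\quad\text{whenever }\Phi(z)\notin\ell.
\end{equation}

Suppose that $z\in N$. Then $\Phi(z)\notin\ell$, and two applications of Lemma~\ref{lemm:menelaus} give $\la(zxy)=0$, contrary to \eqref{eqn:exc}. So $W=0$ as soon as there is an exceptional pair.

Suppose that $z$ is small and $\Phi(z)\notin\ell$. Then $z/xy$ is small by \eqref{eqn:exc}, and $z/x=(z/xy)\,y$ is small by Lemma~\ref{lemm:menelaus}. If $x',y'$ were an exceptional pair with $\Phi(x')\notin\ell$, then both $x'/x$ and $x/x'$ would be small, a contradiction.

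We take $W_0=\ell$ if there is an exceptional pair, and $W_0=W$ otherwise.
\end{proof}

Let $P$ be the set of small $x$ with $\Phi(x)\notin W_0$. It has two properties:

$\bullet$ if $\Phi(x)\notin W_0$ then exactly one of $x,1/x$ lies in $P$;

$\bullet$ if $x,y\in P$ then $\Phi(1-xy)=0$.

\noindent
Let $R\subset\Ker\Phi$ be the group generated by $1-P$, and $M$ the set of nonempty products of elements of $P$.

\begin{lemm}\label{lemm:M}
One has $RM=M=-M$ and $1-M\subset R$. In particular, $1\notin M$.
\end{lemm}

\begin{proof}
For $x\in P$ put $\hat x=x/(x-1)$. Then $\Phi(\hat x)=\Phi(x)$ and $1-\hat x=1/(1-x)$, so that $\hat x\in P$. For $z\in P$ we have
$$
1-z(1-x)=(1-z)(1-\hat zx)\in\Ker\Phi.
$$
Thus $(1-x)P\subset P$. The same holds for $1-\hat x=(1-x)^{-1}$, whence $RP=P$. It follows that $-x=\hat x(1-x)\in P$. This proves the first claim.

For the second we use induction on the number of factors. If $x\in P$ and $1-w\in R$, then $\hat x(1-w)\in P$ and
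$$
1-xw=(1-x)\bigl(1-\hat x(1-w)\bigr)\in R.
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
Put
$$
\cO=\{0\}\cup\{y\in K^*\mid 1/y\notin M\}.
$$
Since $M$ is closed under products and $1\notin M$, the set $\cO$ contains $-1$, and it contains $y$ or $1/y$ for each $y\in K^*$.

We claim that $yM\subset M$ for nonzero $y\in\cO$. It suffices to check that $xy\in M$ for $x\in P$. If $\Phi(xy)\notin W_0$, then $xy$ or $1/xy$ is in $P$, and the second possibility would give $1/y\in M$. If $\Phi(xy)\in W_0$, then $\Phi(y)\notin W_0$, so that $y\in P$ and again $xy\in M$.

The claim implies that $\cO$ is closed under products: if $y,z\in\cO$ and $1/yz\in M$, then $1/z\in M$, which is false. Next, let $y\in\cO\setminus\{0,1\}$. If $w=1/(1-y)$ were in $M$, then
$$
1/y=-w/(1-w)\in M,
$$
by Lemma~\ref{lemm:M}. Thus $1-y\in\cO$. Writing a sum in the form $x+xy$ with $x,y\in\cO$, we conclude that $\cO$ is a valuation ring.

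Its maximal ideal is $M\cup\{0\}$. Hence $1+\m\subset R\subset\Ker\Phi$. If $\Phi(x)\notin W_0$ then $x$ or $1/x$ lies in $M$, and $x$ is not a unit. So $\Phi(\cO^*)\subset W_0$.
\end{proof}

\subsection{Uniqueness}\label{sect:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
Existence follows from Propositions~\ref{prop:diff} and \ref{prop:tame}. Assume that $\Phi$ is differential at $\cO$. Let $\pi:K\to\PP^1(F)$ be the place given by $\pi(x)=\iota(\bar x)$ on $\cO$ and by $\pi(x)=\infty$ elsewhere.

If $\Phi(x)\neq0$ then $\pi(x)=\la(x)$. For units this is \eqref{eqn:ratio}, and for the other $x$ it follows from the proof of Lemma~\ref{lemm:converse}. In particular, $N$ is the set of units outside $\Ker\Phi$, which is nonempty. If $\Phi(x)=0$ and $n\in N$, then $\pi(x)=\la(xn)/\la(n)$. Thus $\pi$ depends only on $\Phi$, and it determines $\cO$ and $\iota$.
\end{proof}

\begin{coro}\label{coro:injective}
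Let $K$ have characteristic $p$, and let $\Phi$ be an alternating map of rank $\ge2$ with kernel $K^{*p}$. Then $\Phi$ is differential at $\cO=K$.
\end{coro}

\begin{proof}
Take $\cO$ as in Theorem~\ref{thm:alt}. Then $1+\m\subset K^p$, so that $\m\subset K^p$. If $\m\neq0$, every element of $K$ is a quotient of two elements of $\m$. Then $K$ is perfect and $\Phi=0$, a contradiction. Thus $\cO=K$, and $\Phi$ is not tame at $\cO$.
\end{proof}

\section{Logarithmic forms}\label{sect:log}

\subsection{Notations}

Let $E$ be a field of characteristic $p$ and $\Omega^1_E$ its module of absolute differentials. The differentials of a $p$-basis of $E$ form a basis of $\Omega^1_E$. In particular, $dz=0$ iff $z\in E^p$, and $\dim\Omega^1_E\ge2$ iff $[E:E^p]\ge p^2$. The map $\dlog y=dy/y$ embeds $k_1(E)$ into $\Omega^1_E$. The forms in its image are called {\em logarithmic}.

\subsection{Multiples of logarithmic forms}

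The following fact is a standard consequence of Cartier's theory.

\begin{lemm}\label{lemm:cartier}
Let $\omega\neq0$ and $\gamma\omega$ be logarithmic forms, with $\gamma\in E$. Then $d\gamma\wedge\omega=0$. If $d\gamma=0$ then $\gamma\in\F_p$.
\end{lemm}

\begin{proof}
Logarithmic forms are closed, which gives the first claim. Write $\omega=\dlog y$ and $\gamma\omega=\dlog z$. Complete $y$ to a $p$-basis. Let $D$ be the derivation of $E$ with $Dy=y$ which vanishes on the other members of this basis. Then $D^p=D$, as both are derivations, and $Dz=\gamma z$. If $d\gamma=0$, we get $\gamma^pz=D^pz=\gamma z$.
\end{proof}

\subsection{Derivations}

\begin{prop}\label{prop:log}
Let $\iota:\ka\to E$ be an embedding and $\partial:\ka\to\Omega^1_E$ a derivation over $\iota$, of rank $\ge2$. Assume that $\partial x/\iota(x)$ is logarithmic for every $x\in\ka^*$. Then $\partial=c\cdot d\circ\iota$ for some $c\in\F_p^*$.
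\end{prop}

\begin{proof}
Let $\partial x\neq0$. Put $\omega=\partial x/\iota(x)$ and $\mu=\iota(x)/(\iota(x)-1)$. The form $\mu\omega=\partial(1-x)/\iota(1-x)$ is logarithmic. Since $x\notin\F_p$ we have $\mu\notin\F_p$. By Lemma~\ref{lemm:cartier},
$$
d\mu=-\frac{d\iota(x)}{(\iota(x)-1)^2}
$$
is a nonzero multiple of $\omega$. Thus $d\iota(x)=\gamma(x)\,\partial x$, with $\gamma(x)\in E^*$.

If $\partial x$ and $\partial z$ are independent, additivity gives $\gamma(x)=\gamma(x+z)=\gamma(z)$. As $\partial$ has rank $\ge2$, the function $\gamma$ is constant. An element of $\Ker\partial$ is a difference of two elements outside $\Ker\partial$. Hence $d\circ\iota=\gamma\,\partial$ on all of $\ka$.

We see that $\gamma\omega=\dlog\iota(x)$ is logarithmic for every $\omega$ as above. By Lemma~\ref{lemm:cartier}, $d\gamma$ is proportional to two independent forms. So $d\gamma=0$ and $\gamma\in\F_p^*$. Take $c=1/\gamma$.
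\end{proof}

\subsection{Homomorphisms}

We can now describe maps which need not be injective or surjective.

\begin{thm}\label{thm:hom}
Let $K$ be any field and $\theta:k_1(K)\to k_1(E)$ a linear map with $\{\theta(x),\theta(1-x)\}=0$ for all $x\neq0,1$. Assume that $\dlog\circ\,\theta$ has rank $\ge2$. Then $\theta(U^1_\cO)=0$ for some valuation ring $\cO$ of $K$ such that one of the following holds:

$\bullet$ $\dlog\theta(U_\cO)$ has rank $\le1$;

$\bullet$ the induced map $k_1(\ka)\to k_1(E)$ equals $c\cdot\iota_*$, for an embedding $\iota:\ka\to E$ and some $c\in\F_p^*$.
\end{thm}

\begin{proof}
The pairing $\dlog a\wedge\dlog b$ factors through $k_2(E)$, so that $\dlog\circ\,\theta$ is alternating. Apply Theorem~\ref{thm:alt}, with $F=E$, and Proposition~\ref{prop:log}.
\end{proof}

\section{Residue fields}\label{sect:res}

\subsection{Units}

Let $F$ have characteristic $p$. Then a homomorphism $\Phi:K^*\to V$ factors through $k_1(K)$.

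\begin{defn}
Denote by $S(\Phi)$ the set of $a\in k_1(K)$ with $\Phi(a)\neq0$ for which there is a $b\in k_1(K)$ such that
$$
\{a,b\}=0,\qquad \Phi(b)\notin\F_p\Phi(a).
$$
\end{defn}

\begin{lemm}\label{lemm:units}
Assume that $\Phi(-1)=0$ and $\Phi(1+\m)=0$, for a valuation ring $\cO$. Then $S(\Phi)\subset U_\cO$. If $\Phi$ is differential at $\cO$, then $S(\Phi)$ generates $U_\cO$.
\end{lemm}

\begin{proof}
Let $Q$ be the quotient of $k_1(K)$ by $U^1_\cO$ and by the class of $-1$, and let $Q_0\subset Q$ be the image of $U_\cO$. The case distinction in the proof of Lemma~\ref{lemm:converse} shows that $x\wedge(1-x)\in\wedge^2Q_0$ for all $x\neq0,1$. Hence $\{a,b\}=0$ implies that $a\wedge b\in\wedge^2Q_0$.

If $a\notin U_\cO$, there is a linear form $\chi:Q\to\F_p$ with $\chi(Q_0)=0$ and $\chi(a)=1$. Contracting $a\wedge b$ with $\chi$ we find that $b=\chi(b)a$ in $Q$. So $\Phi(b)\in\F_p\Phi(a)$, and $a\notin S(\Phi)$.

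Let $\Phi$ be differential at $\cO$ and let $x$ be a unit with $\Phi(x)\neq0$. The coefficient in \eqref{eqn:ratio} is not in $\F_p$. Taking $b=1-x$ we see that $x\in S(\Phi)$. Thus $S(\Phi)$ is the complement of a proper subgroup of $U_\cO$, and it generates $U_\cO$.
\end{proof}

\begin{lemm}\label{lemm:psi}
Let $\cO$ be an admissible ring of $K$. There are a $\ka$-vector space $V\supset\Omega^1_\ka$ and a linear map $\Psi_\cO:k_1(K)\to V$ such that

$\bullet$ $\Psi_\cO(x)=\dlog\bar x$ for $x\in\cO^*$;

$\bullet$ $\Ker\Psi_\cO=U^1_\cO$;

$\bullet$ $\Psi_\cO(a)\wedge\Psi_\cO(b)=0$ whenever $\{a,b\}=0$.

\noindent
In particular, $\Psi_\cO$ is alternating and differential at $\cO$, with $\iota={\rm id}$.
\end{lemm}

\begin{proof}
Let $v:K^*\to\Gamma$ be the valuation of $\cO$, so that $k_1(K)/U_\cO=\Gamma/p$. Choose a linear map $s:k_1(K)\to k_1(\ka)$ extending the projection $U_\cO\to k_1(\ka)$. Put
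$$
V=\Omega^1_\ka\oplus(\ka\otimes_\Z\Gamma),\qquad
\Psi_\cO(a)=\bigl(\dlog s(a),\,1\otimes v(a)\bigr).
$$
The first property is clear. The second holds since $\Gamma/p$ embeds into $\ka\otimes\Gamma$ and $k_1(\ka)$ embeds into $\Omega^1_\ka$. As $\dim\Omega^1_\ka\ge2$, the map is differential at $\cO$. By Lemma~\ref{lemm:converse} it is alternating, so that $\Psi_\cO\wedge\Psi_\cO$ factors through $k_2(K)$.
\end{proof}

\subsection{The correspondence}

Fix a compatible isomorphism $\theta:k_1(K)\to k_1(L)$.

\begin{lemm}\label{lemm:existence}
Let $\cO'$ be an admissible ring of $L$. There are an admissible ring $\cO$ of $K$, an embedding $\iota:\ka\to\ka'$ and a $c\in\F_p^*$ such that
$$
\theta(U_\cO)=U_{\cO'},\qquad\theta(U^1_\cO)\subset U^1_{\cO'},
$$
and such that the induced map $k_1(\ka)\to k_1(\ka')$ is $c\cdot\iota_*$.
\end{lemm}

\begin{proof}
The map $\Phi=\Psi_{\cO'}\circ\theta$ is alternating of rank $\ge2$, with coefficients in $F=\ka'$. Let $\cO$ be a valuation ring given by Theorem~\ref{thm:alt}.

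Since $\theta$ is compatible, $\theta(S(\Phi))=S(\Psi_{\cO'})$. By Lemma~\ref{lemm:units} for $L$, the set $S(\Phi)$ generates $\theta^{-1}(U_{\cO'})$. By the same lemma for $K$, this group lies in $U_\cO$. Hence $\Phi(\cO^*)$ has rank $\ge2$, and $\Phi$ is differential at $\cO$, with some $\iota$ and $\partial$. Using the lemma once more, we see that $S(\Phi)$ generates $U_\cO$. Therefore $\theta(U_\cO)=U_{\cO'}$. Moreover,
$$
\theta(U^1_\cO)\subset\theta(\Ker\Phi)=U^1_{\cO'}.
$$

It follows that $\Phi(\cO^*)$ consists of logarithmic forms in $\Omega^1_{\ka'}$. By Proposition~\ref{prop:log}, $\Phi(x)=c\cdot\dlog\iota(\bar x)$ for $x\in\cO^*$, which identifies the induced map. Finally, $\ka$ has characteristic $p$ and carries a derivation of rank $\ge2$. So $\dim\Omega^1_\ka\ge2$, and $\cO$ is admissible.
\end{proof}

\begin{lemm}\label{lemm:onto}
In Lemma~\ref{lemm:existence}, $\iota$ is an isomorphism and $\theta(U^1_\cO)=U^1_{\cO'}$.
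\end{lemm}

\begin{proof}
Apply Lemma~\ref{lemm:existence} to $\theta^{-1}$ and $\cO$. We obtain an admissible ring $\cO''$ of $L$, an embedding $\iota':\ka''\to\ka$ and a scalar $c'$, with
$$
U_{\cO''}=U_{\cO'},\qquad U^1_{\cO''}\subset\theta(U^1_\cO)\subset U^1_{\cO'}.
$$
Let $y$ be a unit of $\cO''$, with residue $\bar y\in\ka''$. The image of $\theta^{-1}(y)$ in $k_1(\ka)$ is $c'\cdot\iota'(\bar y)$. Hence the image of $y$ in $k_1(\ka')$ is $cc'\cdot\iota\iota'(\bar y)$, and
$$
\Psi_{\cO'}(y)=cc'\cdot\dlog\iota\iota'(\bar y).
$$
The rank of $\Psi_{\cO'}$ on $U_{\cO''}=U_{\cO'}$ is $\ge2$. Thus $\Psi_{\cO'}$ is differential at $\cO''$, with embedding $\iota\iota'$. It is also differential at $\cO'$, with the identity embedding. By the uniqueness in Theorem~\ref{thm:alt}, $\cO''=\cO'$ and $\iota\iota'={\rm id}$. Both claims follow.
\end{proof}

\begin{lemm}\label{lemm:unique}
Two admissible rings $\cO_1,\cO_2$ of a field with $U_{\cO_1}=U_{\cO_2}$ and $U^1_{\cO_1}=U^1_{\cO_2}$ coincide.
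\end{lemm}

\begin{proof}
The restriction of $\Psi_{\cO_2}$ to $\cO_1^*$ defines an alternating map on $\ka_1^*$, of rank $\ge2$ and with kernel $\ka_1^{*p}$. By Corollary~\ref{coro:injective}, this map is differential at the trivial valuation of $\ka_1$. So $\Psi_{\cO_2}$ is differential at $\cO_1$, and Theorem~\ref{thm:alt} gives $\cO_1=\cO_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lemm:existence}, \ref{lemm:onto} and \ref{lemm:unique}, applied to $\theta$ and to $\theta^{-1}$, give the bijection and the pair $(\sigma,c)$. The map $c\cdot\dlog\circ\,\sigma$ on $\ka^*$ depends only on $\theta$ and $\cO$. It is differential at the trivial valuation, with embedding $\sigma$. By Theorem~\ref{thm:alt} it determines $\sigma$, and then also $c$.

Let $\cO_1\subset\cO_2$ be admissible rings of $K$. The image of $\cO_1$ in $\ka_2$ is an admissible ring $\bar\cO_1$. The groups $U_{\cO_1}$ and $U^1_{\cO_1}$ are the preimages of $U_{\bar\cO_1}$ and $U^1_{\bar\cO_1}$ under $U_{\cO_2}\to k_1(\ka_2)$. Let $\cO_3\subset\cO_2'$ be the preimage of $\sigma_2(\bar\cO_1)\subset\ka_2'$, where $\sigma_2$ is the isomorphism attached to $\cO_2$. Then $\cO_3$ is admissible, and $\theta$ carries $U_{\cO_1},U^1_{\cO_1}$ to $U_{\cO_3},U^1_{\cO_3}$. By Lemma~\ref{lemm:unique}, $\cO_1'=\cO_3\subset\cO_2'$. The same argument applies to $\theta^{-1}$.
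\end{proof}

\subsection{Fields of characteristic $p$}

\begin{lemm}\label{lemm:trivial}
Let $\cO$ be an admissible ring of a field $L$ with $U^1_\cO=0$. Then $\cO=L$.
\end{lemm}

\begin{proof}
We have $1+\m\subset L^{*p}$. Assuming that $\m\neq0$, we show that $\ka$ is perfect, contrary to admissibility. If $L$ has characteristic $p$, then $L$ is perfect, as in Corollary~\ref{coro:injective}, and so is $\ka$.

Let $L$ have characteristic zero, so that $0\neq p\in\m$. For $x\in\cO^*$ write $1+px=(1+y_x)^p$. Reducing modulo $\m$ we see that $y_x\in\m$. Expanding the right side gives
$$
y_x^p/p\equiv x \pmod{\m}.
$$
Hence $y_x/y_1$ is a unit whose residue is a $p$-th root of $\bar x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:charp}]
The ring $\cO=K$ is admissible, and $U^1_\cO=0$. The corresponding ring $\cO'$ of $L$ has $U^1_{\cO'}=0$. By Lemma~\ref{lemm:trivial}, $\cO'=L$. The residue fields are $K$ and $L$, and the map induced by $\theta$ is $\theta$ itself. It remains to apply the last part of Theorem~\ref{thm:main}.
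\end{proof}

\section{Galois groups}\label{sect:galois}

\subsection{Cup products}

Let $K$ have characteristic zero and contain a primitive $p$-th root of unity, which we fix. Kummer theory identifies $k_1(K)$ with $H^1(G_K,\Z/p)$. By the theorem of Merkurjev and Suslin \cite{MS}, the cup product induces an isomorphism
$$
k_2(K)\simeq H^2(G_K,\Z/p).
$$

\begin{proof}[Proof of Corollary~\ref{cor:galois}]
Let $H$ be the group of unipotent upper triangular $3\times3$ matrices over $\F_p$. It is a central extension of $(\Z/p)^2$ by $\Z/p$, whose class is the cup product of the two coordinates, up to sign. Thus two characters $\chi,\psi:G_K\to\Z/p$ satisfy $\chi\cup\psi=0$ iff $(\chi,\psi)$ lifts to a continuous homomorphism $G_K\to H$.

Since $H^{(3)}=1$, all such characters and all such lifts factor through $G_K^{[3]}$. An isomorphism $G_K^{[3]}\simeq G_L^{[3]}$ therefore induces a compatible isomorphism $\theta:k_1(K)\to k_1(L)$, and Theorem~\ref{thm:main} applies. Another choice of the roots of unity multiplies $\theta$ by a scalar. This changes neither the bijection nor the isomorphisms $\sigma$.
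\end{proof}

\subsection{Henselian fields}

\begin{coro}
Let $K$ and $L$ be as in Corollary~\ref{cor:galois}. Assume that each of them is henselian with respect to an admissible valuation ring of rank one, not necessarily discrete. Then an isomorphism $G_K^{[3]}\simeq G_L^{[3]}$ induces an isomorphism of the two residue fields.
\end{coro}

\begin{proof}
Let $\cO_0$ be the given ring of $K$. It suffices to show that it is the largest admissible ring. Let $\cO$ be admissible and not contained in $\cO_0$. Then $\cO\neq K$, as $K$ has characteristic zero, and $\cO$ is independent of $\cO_0$, as $\cO_0$ has rank one. By the approximation theorem, every unit of $\cO$ is congruent modulo $\m$ to an element of $1+p^2\m_0$. Such an element is a $p$-th power, by Hensel's lemma. Hence the residue field of $\cO$ is perfect, a contradiction.
\end{proof}

\end{document}
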